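# Counting quadratic points on del Pezzo surfaces of degree at least six

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Manin–Peyre conjecture for $\operatorname{Hilb}^2X$, where $X$ is any del Pezzo surface of degree at least $6$ over any number field. The result holds for every anticanonical adelic height, with an explicit thin exceptional set and with equidistribution. We parametrise the quadratic points over all quadratic fields at once, by a torsor built from binary quadratic forms, and count on it using lattices and sieves.

## 1. Introduction

Let $X$ be a del Pezzo surface over a number field $F$. A point of degree two on $X$ is a rational point of the weak Fano fourfold $V=\operatorname{Hilb}^2X$. The Manin–Peyre conjecture [Pe1] therefore predicts the number of such points of bounded height, after a thin set has been removed.

Le Rudulier [LR], using work of Schmidt [Sch], confirmed the prediction for $\mathbb P^2$ and $\mathbb P^1\times\mathbb P^1$ over $\mathbb Q$; see Guignard [Gu] for projective spaces over number fields. Balestrieri, Destagnol, Lyczak, Park and Rome [BDLPR, Thm. 1.3] then treated the quadrics $X_d=\{x^2-dy^2=zw\}$ over $\mathbb Q$, for heights induced from $\mathbb P^1_{\mathbb Q(\sqrt d)}$. They list the del Pezzo surfaces of degree at least $6$ among the natural next cases. We settle all of these.

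### 1.1. Main results

Let $\Omega_X$ be the splitting field of $\operatorname{Pic}\overline X$. Let $\mathcal Z_X\subset V(F)$ consist of the subschemes $\xi$ with at least one of the following properties:

1. $\xi$ is supported on $X(\Omega_X)$;
2. $\xi$ meets a $(-1)$-curve of $\overline X$;
3. $\xi$ lies in a fibre of a conic bundle $\overline X\to\mathbb P^1$.

The first condition involves finitely many quadratic fields, and the others define proper closed subsets. So $\mathcal Z_X$ is thin [BDLPR, Lem. 4.1].

**Theorem 1.1.** *Let $X$ be a smooth del Pezzo surface of degree at least $6$ over a number field $F$, and suppose that $V=\operatorname{Hilb}^2X$ has a rational point. Choose any adelic metric on $\omega_V^{\vee}$, with relative height $H$ and Tamagawa measure $\omega$. Then, for every continuous function $\varphi$ on $V(\mathbb A_F)$,*
$$\sum_{\substack{\xi\in V(F)\setminus\mathcal Z_X\\ H(\xi)\le B}}\varphi(\xi)=\Big(\alpha(V)\int_{V(\mathbb A_F)}\varphi\,d\omega+o(1)\Big)B(\log B)^{\operatorname{rk}\operatorname{Pic}X}.$$
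*Moreover $\beta(V)=1$ and $\operatorname{Br}V=\operatorname{Br}F$. In particular, Manin's conjecture holds for $V$ with Peyre's constant.*

For non-split $X_d$, the set $\mathcal Z_X$ is the thin set of [BDLPR], so their Theorem 1.3(a) is a special case. Theorem 1.1 covers every smooth quadric surface over every number field, with or without rational points.

The hardest case is degree $6$. Here $\operatorname{Aut}\overline X$ has no open orbit on $V$, so it does not place $V$ in the setting of the recent work [TTT] on homogeneous spaces. For a sextic surface of Picard rank one, Proposition 2.1(c) gives $\alpha(V)=1/3$.

We obtain no explicit error term, and we do not treat degrees at most $5$.

### 1.2. Outline of the proof

We do not count field by field. In §2 we parametrise $V(F)$ by the solutions of
$$f(v)=\gamma N_{A/E}(z).$$
Here $f$ is a binary quadratic form over $F$, $E$ is a cubic étale algebra, $v\in E^2$, and $A$ has rank at most two over $E$. As in Peyre's "all the heights" approach [Pe2], we fix the sizes of all the variables. As in Bhargava's work [Bh], we average over a fundamental domain (§3).

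This leaves a sum of representation numbers at the values $f(v)$, which we expand in §4. Proposition 5.2 gives these values level of distribution $1/2$ outside narrow transition ranges. It uses lattices in $v$ when $|v|^2>|f|$, as Daniel does [Da], and lattices in $f$ when $|v|^2<|f|$.

The transition and boundary ranges are handled in §6 by a sieve bound in the style of Nair–Tenenbaum [NT]. The same bound removes the contribution of non-trivial Hecke characters, a device used by Holowinsky [Ho] and, for Châtelet surfaces, by Woo [Woo]. We evaluate the main term in §7 and conclude in §8.

### Notation

We put $n=[F:\mathbb Q]$ and $\mathbb A=\mathbb A_F$. We write $\mathrm N$ for absolute norms, $c_{\mathfrak d}$ for Ramanujan sums, and $\tau$ for divisor functions, with $\tau(0)=0$. The letters $C$ and $\delta$ denote large and small positive constants, which may change from line to line, and $\epsilon>0$ is arbitrarily small. Adelic measures are Tamagawa measures. With $\rho=\operatorname{rk}\operatorname{Pic}V$, we use
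$$\alpha(V)=\frac1{(\rho-1)!}\int_{C_{\rm eff}(V)^\vee}e^{\langle K_V,\mathbf t\rangle}\,d\mathbf t .$$

## 2. A torsor over the Hilbert scheme

### 2.1. Passing to a sextic surface

The surface $X$ has a point over an extension of degree at most two, and is rational over that extension. We fix a blow-up $\widetilde X\to X$ which is a sextic del Pezzo surface. If $X$ is a form of $\mathbb P^1\times\mathbb P^1$, which we call the *quadric case*, we blow up a general element of $V(F)$. In the other cases of degree at least $7$ we blow up general rational points. Put $\Omega=\Omega_{\widetilde X}$ and
$$\mathcal U(\widetilde X)=\operatorname{Hilb}^2\widetilde X(F)\setminus\mathcal Z_{\widetilde X}\ \subset\ V(F)\setminus \mathcal Z_X .$$
We count the points of $\mathcal U(\widetilde X)$, and return to $\mathcal Z_X$ in §8.2.

The six lines on $\widetilde X$ form a hexagon, whose complement we call $X^\circ$. Let $E$ be the étale algebra of the three pairs of opposite lines, and $L$ that of the two triples of disjoint lines. The algebra of all six lines is $E\otimes L=A\times A''$, where $A''$ corresponds to the lines contracted in $X$.

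Over $\overline F$ there are Cox coordinates $p_j,q_j$ $(1\le j\le3)$, with $p_j=0$ opposite to $q_j=0$. The map $[p_1/q_1:p_2/q_2:p_3/q_3]$ identifies $X^\circ$ with $\mathbb G_m^3/\mathbb G_m$. Setting the contracted coordinates equal to $1$ gives Cox coordinates on $X$. The Néron–Severi torus of $X$ is
$$T_{\rm NS}=\{(s,\ell)\in E^\times\times L^\times:(s\ell)''=1\}/\{(t^{-1},t)\},$$
where $''$ denotes the component in $A''$.

### 2.2. The torsor

Let $f=ax^2+bxy+cy^2$ have discriminant $D$, let $v\in E^2$ and let $z\in A$. For $\gamma\in E^\times$ define the affine variety
$$Y:\quad f(v)=\gamma N_{A/E}(z),$$
where the norm from the zero algebra is $1$. The group
$$G=\{(g,s,\ell)\in \mathrm{GL}_2\times E^\times\times L^\times:(s\ell)''=1\}/\{(t,t^{-1},t)\}$$
acts by $(f,v,z)\mapsto(N_{L/F}(\ell)\,f\circ g^{-1},\ sgv,\ s\ell z)$.

Over $\overline F$ the equations become $f(v_j)=z_jz_j'$, with the contracted coordinates equal to $1$. Put $m_{jk}=\det(v_j,v_k)$ and $m=m_{12}m_{13}m_{23}$. Up to a constant factor, $m$ is the determinant of the linear map $f\mapsto f(v)$.

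Call a rational form $f$ *good* if $D$ is not a square in $\Omega$. Call $(f,v)$, or $(f,v,z)$, good if in addition $m\neq0$. Then $a$ and all the $f(v_j)$ are non-zero.

**Proposition 2.1.** *For a suitable $\gamma$, there is a $G$-stable open subset $Y^{\rm s}$ of the smooth locus of $Y$ and a $G$-torsor $\pi:Y^{\rm s}\to V$ with the following properties.*

*(a) $Y^{\rm s}$ contains every geometric point at which at most one $f(v_j)$ vanishes, some $m_{jk}$ is non-zero, and no pair $(z_j,z_j')$ vanishes.*

*(b) The rational points above $\mathcal U(\widetilde X)$ are exactly the good points.*

*(c) The torsor identifies the character group of $G_{\overline F}$ with $\operatorname{Pic}\overline V$. The effective cone is generated by the weights of $D$, the $m_{jk}$ and the coordinates of $z$. The anticanonical class is $\kappa=N_{A/F}(s\ell)$.*

*(d) $\mathrm H^1(F',G)=1$ for every field $F'\supset F$. The Tamagawa number of $G$ is $1$, $\beta(V)=1$, and $\operatorname{Br}V=\operatorname{Br}F$.*

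*Proof.* First take the split sextic surface and $\gamma=1$. Factor $f=f_1f_2$, and send a general point $(f,v,z)$ to the pair
$$\big\{[f_1(v_j)/z_j']_j,\ [f_2(v_j)/z_j']_j\big\}\subset X^\circ.\tag{2.1}$$
This rational map is $G$-invariant. It is equivariant for $\mathbb G_m^3\rtimes(S_3\times S_2)$, which acts by $(z_j,z_j')\mapsto(t_jz_j,t_j^{-1}z_j')$, by permuting the indices, and by exchanging $z$ and $z'$. The quotient of this group by the diagonal $\mathbb G_m$ is the automorphism group of the split surface.

For our surface, $X^\circ$ is thus a torsor under $(E\otimes L)^1/L^1$, a quotient of norm one tori. Its class is killed by $2$, since $X^\circ$ has a point over a quadratic extension. The obstruction to lifting it to
$$\mathrm H^1(F,(E\otimes L)^1)=E^\times/N(E\otimes L)^\times$$
is killed by $3$, since the norm to $L$ restricts to cubing on $L^1$. So the class lifts to some $\gamma$. After scaling by $F^\times$, we may assume that $\gamma$ is the norm of a geometric element whose $A''$-component is $1$. Twisting (2.1) now gives a rational map $Y\dashrightarrow V$ over $F$. The construction below commutes with the automorphisms used in this twist, so we may work over $\overline F$ with $\gamma=1$.

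Locally on $V$, the universal subscheme is the spectrum of a quadratic algebra $K$, with conjugation $u\mapsto\bar u$ and norm $N$. Choose a basis of $K$ and Cox coordinates $p_j,q_j\in K$, and put
$$f=N,\qquad v_j=p_j\bar q_j,\qquad (z_j,z_j')=(Np_j,Nq_j).\tag{2.2}$$
A change of basis acts through $\mathrm{GL}_2$. Rescaling the Cox coordinates by $(s,(\ell,\ell'))\in T_{\rm NS}(K)$ acts through the element $(\ell\bar\ell',Ns,(N\ell,N\ell'))$ of $G$. These transition functions define a $G$-torsor $\mathcal T\to V$, and (2.2) defines an equivariant map $\mathcal T\to Y$ compatible with (2.1). Each pair $(p_j,q_j)$ is unimodular, so the $j$th equation has non-zero gradient in $(v_j,z_j,z_j')$. Hence the image lies in the smooth locus.

We check injectivity on geometric points, where $K$ is $\overline F\times\overline F$ or $\overline F[\varepsilon]$. Suppose that $(g,s,\ell)$ carries one tuple (2.2) to another. For both algebras, a similitude $g$ of the norm form is an algebra isomorphism followed by multiplication by a unit. Norms are surjective, so after identifying the algebras and rescaling as above we may assume $(g,s,\ell)=1$.

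The matrix $(p_j,q_j)^{t}(\bar p_j,\bar q_j)$ is determined by (2.2), and it determines $(p_j,q_j)$ up to a unit of norm one. Such a unit is again a rescaling. So $(g,s,\ell)$ arises from a change of choices, which proves injectivity. Both $\mathcal T$ and $Y$ have dimension $6+\dim_FA$. By Zariski's main theorem, $\mathcal T\to Y$ is an open immersion. Let $Y^{\rm s}$ be its image.

(a) At such a point $f\ne0$, so $f$ is a norm form. Each singular Hermitian matrix $\left(\begin{smallmatrix}z_j&v_j\\ \bar v_j&z_j'\end{smallmatrix}\right)$ has a non-zero diagonal entry, so it has the shape (2.2). At most one of the $p_j,q_j$ is a non-unit, so they define a morphism $\operatorname{Spec}K\to X$. If it were constant, all the $m_{jk}$ would vanish. Hence it is a closed immersion.

(b) By (2.2), $m=0$ says that one of the three conic bundles on $\widetilde X$ contracts the subscheme, and $\prod f(v_j)=0$ says that it meets the hexagon. By (2.1), the subscheme splits over $\Omega$ exactly when $f$ does.

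(c) There is an exact sequence $1\to\mathrm{GL}_2\to G\to T_{\rm NS}\to1$. The character group of $G$ is therefore $\operatorname{Pic}\overline X\oplus\mathbb Z\cdot(N\ell/\det g)$. The first summand maps by $\mathcal L\mapsto\mathcal L^{[2]}$. The square of the last generator is the weight of $D$, which cuts out the exceptional divisor $\Delta^{[2]}$. The first claim now follows from $\operatorname{Pic}\overline V=\operatorname{Pic}\overline X\oplus\mathbb Z\cdot\frac12\Delta^{[2]}$ [Fo].

The fibres of $Y$ over $(f,v)$ all have the same dimension, so (a) shows that $Y\setminus Y^{\rm s}$ has codimension at least two. Being a complete intersection, $Y$ is normal. Sections of line bundles on $\overline V$ are therefore semi-invariant polynomials. By classical invariant theory, the $\mathrm{SL}_2$-invariants are generated by $D$, the $m_{jk}$, the coordinates of $z$ and the polarisations $f(v_j,v_k)$. The weight of $f(v_j,v_k)$ is the average of those of $z_jz_j'$ and $z_kz_k'$. This gives the effective cone. Finally, the gauge form $df\,dv\,dz/d(f(v)-\gamma Nz)$ has weight $\kappa$.

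(d) The character $N(s)N(\ell)$ splits off the subgroup $\{(t^{-1},t)\}$, and $\operatorname{Pic}\overline X$ is a direct summand of the geometric Picard group of $\widetilde X$. So $T_{\rm NS}$ is a direct factor of the quasi-trivial torus $E^\times\times L^\times$. This gives $\mathrm H^1(F',G)=1$ and $\mathrm H^1(F,\operatorname{Pic}\overline V)=0$. Since $\overline V$ is rational, $\operatorname{Br}V=\operatorname{Br}F$. Since $G^{\rm der}=\mathrm{SL}_2$, we also get $\operatorname{Pic}G=0$. The Tamagawa number of $G$ is $\#\operatorname{Pic}G$ divided by the order of its Tate–Shafarevich set [San], so it equals $1$. ∎

### 2.3. The counting problem on the torsor

Write $E=\prod E_i$ as a product of fields, with $n_i=[E_i:\mathbb Q]$, and correspondingly $A=\prod A_i$ and $v_i=(x_i,y_i)$. The letter $i$ always indexes these factors. Call $i$ *quadratic* if $A_i$ has rank two over $E_i$. It is then *split* or *non-split*, and $\chi_i$ denotes the character of $A_i/E_i$.

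Rank zero occurs only in the quadric case, for one factor $E_o=F$. Let $W$ be the hypersurface $f(v_o)=\gamma_o$ in that case, and the affine space of all $(f,v)$ otherwise.

We lift $\operatorname{Hom}(\operatorname{Pic}V,\mathbb R)$ to the maximal split central torus of $G$, using positive reals embedded diagonally at the infinite places. An element $\mathbf t$ then multiplies $f$ by a real number $T$, multiplies $v_i$ by $U_i$, and multiplies each coordinate of $z$ by a real number which we call its *scale*. Put
$$M_i=TU_i^2,\qquad B=|\kappa(\mathbf t)|=\prod_iM_i^{n_i},\qquad \mathscr L=\log B,\qquad Z=\exp\sqrt{\mathscr L}.$$
For a compactly supported function $\Phi$ on $Y(\mathbb A)$, define
$$\mathcal N_\Phi(\mathbf t)=\frac1B\int_{\mathrm{SL}_2(F)\backslash \mathrm{SL}_2(\mathbb A)}\ \sum_{\mathbf y\in Y(F)\text{ good}}\Phi(g^{-1}\mathbf t^{-1}\mathbf y)\,dg .$$

By the product formula, this vanishes unless $T$, the sizes $U_jU_k$ of the minors $m_{jk}$, and all the scales are $\gg1$. That is, $\mathbf t$ must lie within bounded distance of the dual effective cone, which we assume from now on. We call $\mathbf t$ *generic* if all these quantities are at least $Z$, and no $U_i$ or $U_i^2/T$ lies in $[Z^{-1},Z]$.

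**Theorem 2.2.** *(a) If $\Phi$ is bounded and compactly supported, then $\mathcal N_\Phi(\mathbf t)\ll\mathscr L^\epsilon$.*

*(b) Let $S$ be a large finite set of places and let $\Phi=\Phi_S\prod_{w\notin S}\mathbf 1_{Y^{\rm s}(\mathcal O_w)}$, with $\Phi_S\in C_c(Y^{\rm s}(F_S))$. Then $\mathcal N_\Phi(\mathbf t)\to\int\Phi$ as $B\to\infty$ through generic $\mathbf t$.*

## 3. Preliminaries on boxes

We use the parameters
$$P_e=\mathscr L^{u^{e+1}}\quad(0\le e\le 6),\qquad u=\log\log\log\mathscr L .$$
In the list $\mathscr L,P_0,\dots,P_6,Z$, each term exceeds every fixed power of the previous one. The divisor bound gives
$$\tau(N)\ll\mathscr L^\epsilon\qquad(1\le N\le P_6^C).\tag{3.1}$$

Until §8 we take a *test function* $\Phi=\Psi(f,v)\prod_{i\text{ quadratic}}\phi_i(z_i)$, whose factors are factorisable, compactly supported Schwartz–Bruhat functions. The remaining $z_i$ are determined by $(f,v)$. Summing over $z$ gives $(f,v)\in W(F)$ the weight $\prod R_i(f(v_i))$, where
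$$R_i(\nu)=\sum_{z\in A_i,\ \gamma_iN(z)=\nu}\phi_i(\mathbf t^{-1}z)\ll\mathscr L^C\tau(\nu)\qquad(\nu\ne0).\tag{3.2}$$

### 3.1. Reduction theory

We may take $g=\operatorname{diag}(h,h^{-1})g_0$, with $h\ge1$ a power of $2$ and $g_0$ in a fixed compact set. A given $h$ accounts for measure $O(h^{-2n})$. After multiplying all coordinates by a fixed integer, which only alters $\gamma$, the contributing points are integral. At all infinite places they satisfy
$$a\ll T/h^2,\quad b\ll T,\quad c\ll Th^2,\quad x_i\ll U_ih,\quad y_i\ll U_i/h.\tag{3.3}$$
Since $a\neq0$, we have $h^2\ll T$. We cover the good points by two kinds of boxes, taken with respect to fixed integral bases.

* If all $y_i\ne0$, we use the *ordinary* box (3.3), with *weight* $h^{-2n}$.
* If some $y_\iota=0$, then $m\ne0$ forces $\iota$ to be unique, $E_\iota=F$ and $x_\iota\ne0$. We use the *cuspidal* box obtained by deleting the coordinate $y_\iota$, with weight $(U_\iota h)^{-n}$.

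All sides of these boxes are $\gg1$. Let $\mathbb E$ denote the average over the integral points of a box. A box contributes to $\mathcal N_\Phi$ at most a constant times its weight times $\mathbb E[\mathbf 1_{\rm good}\prod|R_i(f(v_i))|]$. The total weight is $O(1)$, and the boxes of weight less than $1/P$ have total weight $O(1/P)$. We call a box *principal* if its weight is at least $1/P_1$.

Let $S$ consist of the places above $\infty$ and above finitely many primes, including $2$, outside which all our data are unramified and standard. For §8.1 we allow $S$ to include one further prime $p\le P_0$, and allow $\Psi$ to be multiplied by the indicator of any set of classes modulo $p^2$. All estimates are uniform in these choices. Ideals are taken prime to $S$ unless they are generated by coordinates.

We call $\nu\in E_i$ *moderate* if $|\nu/M_i|_w\ge1/P_2$ for all $w$ above $S$. Here $M_i$ acts only at the infinite places.

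### 3.2. Tame variables and sparse events

A function on a box is *tame* if each of its moments is $\mathscr L^{O(1)}$. A quantity is *negligible* if it is $O(P_1^{-\delta})$, and an event is *sparse* if its probability is negligible. By Cauchy–Schwarz, a tame function contributes negligibly on a sparse event.

We use three standard facts. Let $\mathcal P$ be a non-zero integer polynomial of bounded degree in boundedly many variables. If it is primitive, then
$$\text{the density of }\{p^e\mid\mathcal P\}\text{ is }\ll p^{-\max(1,\delta e)}.\tag{3.4}$$
On a box with sides at least $P$, the event $|\mathcal P|\le\eta\sup|\mathcal P|$ has probability $\ll\eta^\delta+P^{-1}$. Finally, for fixed $s,\eta>0$, Landreau's inequality [La] states that
$$\tau(N)^s\ll\sum_{d\mid N,\ d\le N^\eta}\tau(d)^C.\tag{3.5}$$

**Lemma 3.1.** *For a fixed polynomial $\mathcal P$, the function $\tau(\mathcal P)$ is tame on any centred box with sides between $1$ and $B^C$.*

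*Proof.* Fix all variables except one with the longest side. The coefficients are then bounded by a power of that side. By (3.4) and (3.5), the $s$th moment in the remaining variable is $\ll\mathscr L^C\tau(c_0)^s$, where $c_0$ is the content. The content divides every coefficient, so we conclude by induction on the number of variables. ∎

In particular $R_i(f(v_i))$ is tame, and the non-principal boxes contribute negligibly.

**Lemma 3.2.** *The following hold in each box of §3.1.*

*(a) The event that $f(v_i)$ is non-zero but not moderate is sparse.*

*(b) For each of the ideals $(a,c)$, $(y_i,x_i)$ and $(a,y_i)$, the probability that its norm exceeds $P$, while those of its generators which are $a$ or $y_i$ are non-zero, is $\ll\mathscr L^CP^{-\delta}$.*

*(c) For any $D_0\in F$, the probability that $a\neq0$ and $D\in D_0F^2$ is $\ll T^{-1/2}$.*

*Proof.* (a) Put $\mathcal P=N_{E_i/\mathbb Q}f(v_i)$. The event implies that $|\mathcal P|\ll M_i^{n_i}/P_2$, or that $|\mathcal P|_p\le 1/P_2$ for a prime $p$ of $S$. Fix the coordinates whose sides are shorter than $P_1$. Every monomial of $\mathcal P$ has size $M_i^{n_i}$ on the box. So the specialised polynomial, if non-zero, has supremum at least $M_i^{n_i}P_1^{-C}$ and content at most $P_1^C$. Now apply the sublevel estimate, and (3.4) with the largest power $p^e\le P_1$.

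(b) The first generator has a tame number of divisors. The second is a non-zero multiple of a given ideal $\mathfrak e$ with probability $\ll1/\mathrm N\mathfrak e$. If instead $c$ or $x_i$ vanishes, then its side is $\gg P^\delta$, being at least as long as that of $a$ or $y_i$ respectively.

(c) There are $\ll T^{n+\epsilon}$ possible values of $D$ and $\ll T^n$ values of $b$. These leave $\ll T^\epsilon$ pairs $(a,c)$ with $ac\neq0$, while the box contains $\asymp T^{3n}$ forms. The event $c=0$ has probability $\ll T^{-n}$. ∎

### 3.3. Quadratic characters

Let $\chi_D$ be the quadratic residue symbol of $D$ on the ideals of $E_i$. In this subsection $\mathbb E$ is restricted to good $f$. We need a weak form of the quadratic large sieve [HB] which loses only logarithms.

**Lemma 3.3.** *If $|\beta(\mathfrak d)|\le1$ and $1\le Q\le B^C$, then*
$$\Sigma:=\mathbb E\Big|\sum_{\mathrm N\mathfrak d\le Q}\beta(\mathfrak d)\chi_D(\mathfrak d)\Big|\ll\mathscr L^CQ\,(Q^{-\delta}+T^{-\delta}).$$

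*Proof.* Suppose that $Q\le T^{1/10}$. The average of $\chi_D(\mathfrak d\mathfrak d')$ over $c$ is $O(Q^2/T)$, unless every prime dividing $N_{E_i/F}(\mathfrak d\mathfrak d')$ to odd order divides $a$. There are $\ll\tau(a)Q^{1+\epsilon}$ such pairs. So $\Sigma^2\ll\mathscr L^CQ^{1+\epsilon}+Q^4/T$.

Otherwise take a large fixed integer $s$. Hölder's inequality in $f$, followed by Cauchy–Schwarz in the product $\mathfrak e=\mathfrak d_1\cdots\mathfrak d_s$, gives
$$\Sigma^{2s}\ll\mathscr L^CQ^s\,\mathbb E_{f,f'}\Big|\sum_{\mathrm N\mathfrak e\le Q^s}\chi_{DD'}(\mathfrak e)\Big|.$$
By Lemma 3.2(c), $DD'$ is a square in $E_i$ with probability $\ll T^{-1/2}$. In the other cases the character is non-principal, with modulus of norm $\ll T^C$. The inner sum is then $\ll T^CQ^{s(1-\delta)}\ll Q^s/T$. ∎

Let $\bar c_f(\mathfrak d)$ be the mean of $c_{\mathfrak d}(f(v_i))$ over $v_i \bmod\mathfrak d$, and let $\varrho_f(\mathfrak q)$ be the density of the $v_i$ with $\mathfrak q\mid f(v_i)$. Both are multiplicative, and $\mathrm N\mathfrak q\,\varrho_f(\mathfrak q)=\sum_{\mathfrak d\mid\mathfrak q}\bar c_f(\mathfrak d)$. Evaluating Gauss sums gives
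$$\bar c_f(\mathfrak p^e)=\chi_D(\mathfrak p)^e\Big(1-\frac1{\mathrm N\mathfrak p}\Big)\ \ \text{if }\mathfrak p\nmid D,\qquad
\frac{|\bar c_f(\mathfrak p^e)|}{\mathrm N\mathfrak p^{e}}\le\mathrm N\mathfrak p^{-\max(e-e_0,0)/2}\ \ \text{if }\mathfrak p^{e_0}\|(a,b,c).\tag{3.6}$$

**Lemma 3.4.** *(a) Let $T\ge P_4$ and $|\beta|\le1$. Then the sum $\sum_{P_4<\mathrm N\mathfrak d\le B^C}\beta(\mathfrak d)\bar c_f(\mathfrak d)/\mathrm N\mathfrak d$ is tame, and its absolute mean is $\ll P_4^{-\delta}$.*

*(b) Let $\theta$ be a fixed bounded real function on primes. Suppose that $T\ge P_1$ or that $\theta\in\{1,\chi_i\}$. Then, outside a sparse set of good $f$,*
$$\sum_{\mathrm N\mathfrak p\le x}\frac{\theta(\mathfrak p)\chi_D(\mathfrak p)}{\mathrm N\mathfrak p}\le\epsilon\log\mathscr L\qquad\text{for all }x\le B^C.$$

*Proof.* (a) Tameness follows from (3.6) and Lemma 3.1. Write $\mathfrak d=\mathfrak e\mathfrak d'$, with $\mathfrak e\mid D^\infty$ and $\mathfrak d'$ prime to $D$, and fix a small $\eta>0$. For each $\mathfrak e$ with $\mathrm N\mathfrak e\le P_4^\eta$, apply Lemma 3.3 to dyadic ranges of $\mathfrak d'$. For the other $\mathfrak e$, use
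$$\sum_{\mathfrak e\mid D^\infty}|\bar c_f(\mathfrak e)|\,\mathrm N\mathfrak e^{-3/4}\ll\tau(D)^C\,\mathrm N(a,b,c)^{1/4},$$
after discarding the forms with $\mathrm N(a,b,c)>P_4^{\eta/2}$ by Lemma 3.2(b).

(b) If $T\ge P_1$, bound the primes of norm at most $P_1$ trivially, and apply Lemma 3.3 to dyadic ranges of the rest. If $T<P_1$, then $\theta\chi_D$ is non-principal because $f$ is good. The sum is then $\log L(1+1/\log x,\theta\chi_D)+O(1)\le C\log\log P_1$. ∎

## 4. Representation numbers

Fix a quadratic index $i$. For a place $w$ of $E_i$, let $\sigma_w$ be the density of the push-forward of $\phi_{i,w}(z)\,dz$ under $\gamma_iN$. Let $\sigma_i$ be the product of the $\sigma_w$ above $S$. We have $\sigma_w(\nu)\ll1+\big|\log|\nu|_w\big|$, and outside $S$
$$\sigma_{\mathfrak p}(\nu)=\Big(1-\frac{\chi_i(\mathfrak p)}{\mathrm N\mathfrak p}\Big)\sum_{\mathfrak p^e\mid\nu}\chi_i(\mathfrak p^e)=\sum_{e\ge0}\frac{\chi_i(\mathfrak p^e)c_{\mathfrak p^e}(\nu)}{\mathrm N\mathfrak p^e}.\tag{4.1}$$

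### 4.1. Split indices

Let $M'\le M_i^{1/2}$ be the smaller of the two scales of $z_i$. Put $\overline R_i=R_i$. Then
$$\overline R_i(\nu)=\sum_{\mathfrak q\mid\nu}\alpha_{\mathfrak q}(\nu/M_i),\tag{4.2}$$
where $\alpha_{\mathfrak q}(\nu)=\sum_{z\mathcal O_{E_i,S}=\mathfrak q}\phi_{i,S}\big(z/M',\,M'\nu/(\gamma_iz)\big)$.

For moderate arguments, $P_2^{-1}\ll|z/M'|_w\ll1$ at all $w$ above $S$. Each $\mathfrak q$ has $\ll(\log P_2)^C$ such generators, and $\mathrm N\mathfrak q$ lies in one of $O(\log P_2)$ fixed dyadic ranges. Hence $R_i(\nu)\ll\mathscr L^\epsilon\Delta(\nu)$, where
$$\Delta(\mathfrak a)=\max_x\#\{\mathfrak q\mid\mathfrak a:x<\mathrm N\mathfrak q\le ex\}$$
is Hooley's function. It satisfies $\Delta(\mathfrak a\mathfrak b)\le\Delta(\mathfrak a)\tau(\mathfrak b)$. By Sofos [So, Thm. 1.1], in any number field
$$\sum_{\mathrm N\mathfrak a\le x}\frac{\Delta(\mathfrak a)}{\mathrm N\mathfrak a}\ll(\log x)^{1+\epsilon}.\tag{4.3}$$

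### 4.2. Non-split indices

Let $\mathcal K_i$ be the compact adelic quotient of the norm one torus of $A_i/E_i$. Translating $\phi_i$ makes $R_i(\nu)$ a function on $\mathcal K_i$. Let $R_{i,\psi}(\nu)$ be its Fourier coefficient at a character $\psi$, and put $\overline R_i=R_{i,1}$. These coefficients satisfy (3.2).

Each coefficient unfolds to a product of local integrals, and vanishes unless $\psi$ is unramified outside $S$. For moderate $\nu$ we obtain $R_{i,\psi}(\nu)\ll\mathscr L^\epsilon r_\psi(\nu)$. Here $r_\psi$ is multiplicative, $0\le r_\psi\le r_1=1*\chi_i$, and at a split prime
$$r_\psi(\mathfrak p)=|1+\tilde\psi(\mathfrak P)|,\qquad\tilde\psi(z)=\psi(z/\bar z),\quad \mathfrak P\mid\mathfrak p.$$
If $\psi\ne1$, then $\tilde\psi$ is a non-trivial Hecke character of $A_i$, by Hilbert 90. For $|t|=1$ we have $|1+t|\le\sqrt2+\operatorname{Re}t/\sqrt2$, and the split primes have density $\frac12$. Hence
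$$\sum_{\mathrm N\mathfrak p\le x}\frac{r_\psi(\mathfrak p)-1}{\mathrm N\mathfrak p}\le-\frac14\log\log x+O_\psi(1)\qquad(\psi\neq1).\tag{4.4}$$

The torus has Tamagawa number $2$. Together with the Hasse norm theorem, this gives
$$\overline R_i(\nu)=\frac{\sigma_i(\nu/M_i)}{2L^S(1,\chi_i)}\sum_{\mathfrak q\mid\nu}\chi_i(\mathfrak q).$$
If the first factor is non-zero, reciprocity shows that $\chi_i$ is trivial on the ideal of $\nu$. So complementary divisors have the same character value. Choose a smooth $\eta$ with $\eta(t)+\eta(1/t)=1$ and $\eta(t)=0$ for $t\ge2$. Then (4.2) holds with
$$\alpha_{\mathfrak q}(\nu)=\frac{\sigma_i(\nu)\chi_i(\mathfrak q)}{L^S(1,\chi_i)}\,\eta\Big(\frac{\mathrm N\mathfrak q}{|M_i\nu|_S^{1/2}}\Big).$$

### 4.3. Ramanujan expansions

A function has *complexity at most $P$* if it is bounded by $P$, is $P$-Lipschitz at the infinite places, and is periodic at the finite places modulo an integer at most $P$.

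Fix a cutoff $0\le\vartheta_i\le1$ on $E_{i,S}$ of complexity $P_2^C$. We take it equal to $1$ when all $|\nu|_w\ge1/P_2$, and equal to $0$ when some $|\nu|_w<1/(2P_2)$.

**Lemma 4.1.** *For integral $\nu$ we have*
$$\vartheta_i(\nu/M_i)\overline R_i(\nu)=\sum_{\mathrm N\mathfrak d\ll M_i^{n_i/2}}\beta_{i,\mathfrak d}(\nu/M_i)\frac{c_{\mathfrak d}(\nu)}{\mathrm N\mathfrak d}.$$
*The functions $\beta_{i,\mathfrak d}$ are $O(\mathscr L^C)$, are supported in the support of $\vartheta_i$, and have complexity $P_2^C$ with a common period. If $\mathbf t$ is generic and $\mathrm N\mathfrak d\le P_5$, then $\beta_{i,\mathfrak d}=\chi_i(\mathfrak d)\vartheta_i\sigma_i+O(Z^{-\delta})$.*

*Proof.* Insert $\mathbf 1_{\mathfrak q\mid\nu}=\mathrm N\mathfrak q^{-1}\sum_{\mathfrak d\mid\mathfrak q}c_{\mathfrak d}(\nu)$ in (4.2). This gives $\beta_{i,\mathfrak d}=\vartheta_i\sum_{\mathfrak e}\alpha_{\mathfrak d\mathfrak e}/\mathrm N\mathfrak e$. The bounds follow because $\phi_i$ varies smoothly under dilations.

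In the non-split case, the sum over $\mathfrak e$ is a smoothed partial sum of $L^S(1,\chi_i)$ of length at least $Z^\delta$. In the split case it is a Riemann sum, of mesh at most $Z^{-\delta}$, for $\int\phi_{i,S}(z,\nu/\gamma_iz)\,dz/|z|_S=\sigma_i(\nu)$. ∎

We shall also use
$$\frac{c_{\mathfrak d}(\nu)}{\mathrm N\mathfrak d}=\sum_{\mathfrak q\mathfrak e=\mathfrak d}\frac{\mu(\mathfrak e)}{\mathrm N\mathfrak e}\mathbf 1_{\mathfrak q\mid\nu},\qquad\text{so that}\quad\sum_{\mathrm N\mathfrak d\le B^C}\frac{|c_{\mathfrak d}(\nu)|}{\mathrm N\mathfrak d}\ll\mathscr L\tau(\nu)\quad(\nu\ne0).\tag{4.5}$$

## 5. Lattices and the level of distribution

The next lemma bounds the error in a lattice point count by the number of lattice points in a smaller box. This makes the errors easy to sum over many lattices.

**Lemma 5.1.** *Let $\Lambda\subset\mathbb R^k$ be a lattice, let $\mathcal B$ be a centred box and let $\lambda\ge1$. For every box $\mathcal B'\subset\mathcal B$ and every translate $\Lambda'$ of a finite index sublattice of $\Lambda$,*
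$$\#(\Lambda'\cap\mathcal B')-\frac{\operatorname{vol}\mathcal B'}{\det\Lambda'}\ll_k\lambda^{k-1}\,\#(\Lambda\cap\lambda^{-1}\mathcal B).$$

*Proof.* Rescale $\mathcal B$ to the unit cube, and let $\mu_1,\dots,\mu_k$ be the successive minima of $\Lambda$. By Davenport's lemma, the left side is $\ll\sum_{e<k}(\mu_1\cdots\mu_e)^{-1}$. On the other hand, $\#(\Lambda\cap\lambda^{-1}\mathcal B)\gg\lambda^{-e}(\mu_1\cdots\mu_e)^{-1}$ for each $e$. ∎

A *cell* is the intersection of a sub-box with a residue class to any modulus. Given a congruence condition, consider the difference between the number of its solutions in a cell and the expected number, namely volume times density. Its *discrepancy* is the supremum of the absolute value of this difference over all cells, divided by the volume of the box. A subscript indicates which variables are summed.

Let $\mathcal Q_i$ consist of the ideals of norm $\ll M_i^{n_i/2}$, together with the squares of the primes among them. Call $v$ *general* if $m\ne0$ and $x_iy_i\neq0$ for all non-cuspidal $i$.

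**Proposition 5.2.** *(a) Let $\lambda\ge1$ and $U_i^2\ge\lambda^4T$. Then*
$$\lambda\sum_{\mathfrak q\in\mathcal Q_i}\operatorname{disc}_{v_i}\big(\mathfrak q\mid f(v_i)\big)$$
*is a tame function of the good form $f$.*

*(b) Let $\mathbf t$ be generic and let the box be principal. Let $I$ be a non-empty set of quadratic indices with $U_i^2\le T/Z$. Then*
$$\mathbb E_v\,\mathbf 1_{v\text{ general}}\sum_{(\mathfrak q_i)\in\prod_I\mathcal Q_i}\operatorname{disc}_f\big(\mathfrak q_i\mid f(v_i)\text{ for all }i\in I\big)\ll\frac{\mathscr L^C}{P_6}.$$

*Proof.* (a) If $f$ is anisotropic at $\mathfrak p$, the condition $\mathfrak p^e\mid f(v_i)$ defines a lattice. Otherwise $f=f_1f_2$ with integral local linear forms, and the indicator of the condition is
$$\sum_{k=0}^e\mathbf 1[\mathfrak p^k\mid f_1,\ \mathfrak p^{e-k}\mid f_2]-\sum_{k=1}^e\mathbf 1[\mathfrak p^k\mid f_1,\ \mathfrak p^{e+1-k}\mid f_2].$$
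So $\mathbf 1_{\mathfrak q\mid f(v_i)}$ is a signed sum of at most $\tau(\mathfrak q^2)$ indicators of lattices, on each of which $\mathfrak q\mid f(v_i)$.

Apply Lemma 5.1 and sum over $\mathfrak q$. The sides of the shrunken box are $\gg1$, because $h^2\ll T$. A non-zero vector is counted at most $\tau(f(v_i))^C$ times, which gives a tame contribution by Lemma 3.1. The zero vector contributes $\ll\mathscr L^CM_i^{n_i/2}(\lambda/U_i)^{2n_i}\le\mathscr L^C$.

(b) We are not in the quadric case, since there $U_o^2=1/T$ and so $U_i^2\ge TZ^2$. The side of $a$ is therefore at least $Z/P_1^2$, and in a cuspidal box it is at least $M_\iota/P_1^2$.

For fixed $v$, the conditions define a lattice of forms. Apply Lemma 5.1 with $\lambda=P_6$. It suffices to show that
$$\mathbb E\prod_{i\in I}e_i(f(v_i))\ll\mathscr L^C,\qquad e_i(\nu)=\begin{cases}\tau(\nu),&\nu\ne0,\\ M_i^{n_i/2},&\nu=0,\end{cases}$$
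where $v$ is general and $f$ now runs over the shrunken box.

Since $M_i^{1/2}\le TZ^{-1/2}$, the form $f=0$ contributes $\ll\lambda^{3n}Z^{-1/2}\ll1$. For the cuspidal index, $f(v_\iota)=0$ means $a=0$. This has probability $\ll(\lambda P_1^2/M_\iota)^n\ll1/e_\iota(0)$.

For $f\neq0$, let $I'$ be the set of non-cuspidal $i\in I$ with $f(v_i)=0$, and put $k=\sum_{I'}[E_i:F]$. Since $m\ne0$, we have $k\le2$. If $k=0$, apply Lemma 3.1, treating $a=0$ separately.

If $k\ge1$, fix the first $3-k$ of the coefficients $a,b,c$, and fix all the $x_i$. Since the $y_i$ are non-zero, these coefficients and the $k$ roots determine $f$. In particular they do not all vanish. If $a'$ is the first non-zero one, then $y_i\mid a'x_i^2$ for $i\in I'$, which leaves $\ll T^\epsilon$ choices for each $y_i$. All the divisor weights, and $\lambda$, are also $\ll T^\epsilon$. The contribution is therefore
$$\ll T^\epsilon\,T^{-kn}h^{-2n}\prod_{i\in I'}\Big(\frac h{U_i}\Big)^{n_i}\big(T^{1/2}U_i\big)^{n_i}=T^{\epsilon-kn/2}h^{(k-2)n}\ll1.\qquad∎$$

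## 6. Upper bounds

We can afford to lose a factor $\mathscr L^\epsilon$, so a simple form of the Nair–Tenenbaum bound is enough.

**Lemma 6.1.** *Let $P_4\le Q\le B^C$, and consider a box with sides between $Q^{1/2}$ and $Q^C$. Let $\mathcal F$ be a polynomial of bounded degree in boundedly many integer variables. Assume that its coefficients are integers of size at most $Q^C$ in a product of some of the $E_i$, and that its norm polynomial is $c_0\mathcal P$, with $\mathcal P$ primitive and $1\le c_0\le P_2^C$.*

*Let $r\ge0$ satisfy $r(0)=0$, $r(1)=1$, and $r(\mathfrak a\mathfrak b)\le r(\mathfrak a)\tau(\mathfrak b)$ for coprime ideals. Let $1\le q\le B^C$ and $Q_0=Q^{1/(\log\mathscr L)^3}$. Let $\mathfrak a^*$ be the part of $\mathcal F(x)$ above the primes $p\le Q_0$ with $p\nmid q$, where the coordinates of $x$ are Haar-random in $\widehat{\mathbb Z}$. Then*
$$\mathbb E\,r(\mathcal F)\ll\mathscr L^\epsilon\,\mathbb E\,r(\mathfrak a^*)+\mathscr L^{-1}.$$

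*Proof.* By (3.4) and (3.5), all the divisor functions below are tame. So we may discard any event whose probability is smaller than every power of $1/\mathscr L$.

Let $\mathcal P^+$ be the part of $\mathcal P(x)$ composed of primes exceeding $Q_0$. The same two estimates give
$$\mathbb E\,\tau(\mathcal P^+)^s\ll_s\prod_{Q_0<p\le Q}(1+C_s/p)\ll(\log\mathscr L)^{O_s(1)}$$
for every $s$. We may therefore assume that $\tau(\mathcal P^+)\le\mathscr L^\epsilon$. Using (3.1) for $c_0$, we may replace $\mathcal F(x)$ by its part above the primes $p\le Q_0$.

Suppose that the $Q_0$-smooth part of $\mathcal P(x)$ equals $d\le Q^\delta$. This event is a union of residue classes modulo $C!\,c_0d^2$, sifted by the remaining primes $p\le Q_0$. On each class the smooth part of $\mathcal F(x)$ is constant. By (3.4) the sieve has bounded dimension. The fundamental lemma shows that each sifted class has its Haar probability, with relative error $O(\exp(-\delta(\log\mathscr L)^3))$ and total additive error $O(Q^{-\delta})$.

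By Rankin's trick, the Haar probability that $d>Q^\delta$ is smaller than every power of $1/\mathscr L$. Hence so is the total variation distance between the two laws of the smooth part.

In the Haar model, distinct rational primes are independent. Removing those dividing $q$ costs a factor $\tau(c_0)^C\prod_{p\mid q}(1+C/p)\ll\mathscr L^\epsilon$. ∎

**Proposition 6.2.** *In every principal box,*
$$\mathbb E\,\mathbf 1_{\rm good}\prod_i|R_i(f(v_i))|\ll\mathscr L^\epsilon.$$
*If $\mathbf t$ is generic and the non-split $R_i$ are replaced by $R_{i,\psi_i}$, for fixed $\psi_i$ not all trivial, then the bound improves to $\mathscr L^{-\delta}$.*

*Proof.* We discard the sparse events of Lemma 3.2(a), of Lemma 3.2(b) with $P=P_1$, and of Lemma 3.4(b). By Gauss's lemma, the contents of the polynomials used below are then at most $P_2^C$. By §4, each weight is $\ll\mathscr L^\epsilon r_i(f(v_i))$, where $r_i$ is $\Delta$, $1*\chi_i$ or $r_{\psi_i}$. We average over the variables in three stages.

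*Indices with $U_i\ge TP_4$.* Fix $f$ and average over $v_i$. If $i$ is non-split, Lemma 6.1 with $Q=U_i$ and (3.6) give the bound
$$\mathscr L^\epsilon\exp\Big(\sum_{\mathrm N\mathfrak p\le Q_0}\frac{(1+\chi_D(\mathfrak p))(r_i(\mathfrak p)-1)}{\mathrm N\mathfrak p}\Big)+\mathscr L^{\epsilon-1}.$$
By Lemma 3.4(b), this is
$$\ll\mathscr L^\epsilon\exp\Big(\sum_{\mathrm N\mathfrak p\le Q_0}\frac{r_i(\mathfrak p)-1}{\mathrm N\mathfrak p}\Big).\tag{6.1}$$

If $i$ is split, use (4.2) and Proposition 5.2(a) with $\lambda=P_1$. Up to a negligible multiple of a tame function, we obtain $\mathscr L^\epsilon$ times the largest dyadic sum $\sum_{x<\mathrm N\mathfrak q\le2x}\varrho_f(\mathfrak q)$. By (3.4) and (3.1), $\sum_{\mathfrak e\mid D^\infty}\varrho_f(\mathfrak e)\ll\mathscr L^\epsilon$. For $\mathfrak q$ prime to $D$ we have $0\le\mathrm N\mathfrak q\,\varrho_f(\mathfrak q)\le\tau(\mathfrak q)$. The Halberstam–Richert bound [HT, Thm. 01] then shows that a dyadic sum over such $\mathfrak q$ is
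$$\ll\exp\Big(\sum_{\mathrm N\mathfrak p\le 2x}\frac{\chi_D(\mathfrak p)}{\mathrm N\mathfrak p}\Big)\ll\mathscr L^\epsilon.$$

*The other non-cuspidal indices.* If $T\le P_4$, their weights are $\ll\mathscr L^\epsilon$ by (3.1). Otherwise fix $v$, and in a cuspidal box fix $a$ as well. Apply Lemma 6.1 to all these indices together, with $Q=T$ and with the remaining coefficients of $f$ as variables. We take $q$ divisible by $\mathrm N(m^2)$ and by the primes of $S$.

At the other primes, the values $f(v_i)$ are jointly uniformly distributed. So the exponents of the prime ideals in $\mathfrak a^*$ are independent and geometric, and the expectation factors over $i$. A non-split index contributes (6.1). By Rankin's trick and (4.3), a split index contributes
$$\ll\frac{\mathscr L^\epsilon}{\log Q}\sum_{\mathrm N\mathfrak a\le Q}\frac{\Delta(\mathfrak a)}{\mathrm N\mathfrak a}\ll\mathscr L^{2\epsilon}.$$

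*The cuspidal index.* Here $f(v_\iota)=ax_\iota^2$ with $x_\iota\ll P_1$. If the side of $a$ is at most $P_4$, use (3.1). Otherwise apply Lemma 6.1 in the variable $a$, with $Q$ equal to that side, and argue as in the previous stage.

The quantity (6.1) is always $\ll\mathscr L^\epsilon$, which proves the first claim. For generic $\mathbf t$, every non-split index has been treated by Lemma 6.1 with $Q\ge Z^{1/2}$, so that $\log Q_0\ge\mathscr L^{1/3}$. By (4.4), an index with $\psi_i\neq1$ contributes $\ll\mathscr L^{\epsilon-1/12}$. ∎

Every bounded compactly supported function is dominated by a test function, so this proves Theorem 2.2(a).

## 7. The main term

Let $\overline{\mathcal N}_\Phi$ be the average of $\mathcal N_{k\Phi}$ over $k\in\mathcal K=\prod\mathcal K_i$. It is obtained from $\mathcal N_\Phi$ by replacing each $R_i$ by $\overline R_i$.

**Proposition 7.1.** *For generic $\mathbf t$ we have $\overline{\mathcal N}_\Phi(\mathbf t)=\int\Phi+O(P_1^{-\delta})$.*

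*Proof.* Divide the quadratic indices into the set $J$ where $U_i^2\ge TZ$ and the set $I$ where $U_i^2\le T/Z$. Put
$$R_i^\sharp(\nu)=(\vartheta_i\sigma_i)(\nu/M_i)\sum_{\mathrm N\mathfrak d\le P}\frac{\chi_i(\mathfrak d)c_{\mathfrak d}(\nu)}{\mathrm N\mathfrak d},$$
with $P=P_4$ for $i\in J$ and $P=P_5$ for $i\in I$. Steps 1–3 show that replacing each $\overline R_i$ by $R_i^\sharp$ causes a negligible error.

By (4.5), all the weights that occur are tame. So we may fix $g$ and a principal box, and insert the cutoffs $\vartheta_i$. Every side of the box is at least $Z^{1/2}$, except those of $x_\iota$ and, in the quadric case, $a$. We keep these short coordinates non-zero. The points which are not good, or for which $v$ is not general, then have probability $O(Z^{-\delta})$. We add or remove them as convenient.

*Step 1: separating the variables.* Insert Lemma 4.1. Partition the box into $P_3^{O(1)}$ cells by fixing the short coordinates, cutting the other sides into $P_3$ parts, and fixing a residue class modulo a common period supported on $S$. On each cell, $\Psi$ and all the $\beta_{i,\mathfrak d}$ vary by $O(P_2^C/P_3)$. We replace them by their values at one point of the cell, with negligible error. On cells meeting the support of the cutoffs, no $f(v_i)$ with $i$ quadratic vanishes.

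The coefficients are now constants of size $O(\mathscr L^C)$. It suffices to truncate the sums over $\mathfrak d$ with an error $O(P_4^{-\delta})$ for each cell.

*Step 2: the indices in $J$.* We treat one $i\in J$ at a time, summing over $v_i$ first. By (4.5) and Proposition 5.2(a) with $\lambda=P_6$, we may replace $c_{\mathfrak d}(f(v_i))$ by $\bar c_f(\mathfrak d)$ in the terms with $\mathrm N\mathfrak d>P_4$. The other weights are tame. By Lemma 3.4(a) and Cauchy–Schwarz, these terms contribute $O(P_4^{-\delta})$.

*Step 3: the indices in $I$.* By Lemma 3.2(b), we may restrict to general $v$ with all $\mathrm N(x_i,y_i)\le P_4$. Expand the truncated sums for $J$ into $P_4^{O(1)}$ terms. For fixed $v$, each term is periodic in $f$. So we refine the cell to residue classes of $f$ modulo an integer $q\le P_4^C$. By (4.5) and Proposition 5.2(b), we may replace the sum over $f$ by its expected value, with total error $P_4^C/P_6$.

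Let $\mathcal O_I$ be the ring of integers of $\prod_IE_i$, and regard $\mathfrak d=(\mathfrak d_i)_{i\in I}$ as an ideal of it. Let $\Lambda\subset\mathcal O_I$ be the group of values $q\,f(v_I)$ for integral $f$, and let $t$ be the order of its image modulo $\mathfrak d$.

Write $c_{\mathfrak d}$ as a sum of primitive additive characters. Only those trivial on $\Lambda$ survive the average over a residue class of $f$. Since $\Lambda\supset q\,\mathrm N(m^2)\mathcal O_I$ away from $S$, the average of $c_{\mathfrak d}(f(v_I))/\mathrm N\mathfrak d$ vanishes unless $\mathfrak d\mid q\,\mathrm N(m^2)$. In all cases it is at most $1/t$ in absolute value.

Now $\mathfrak d_i$ divides $tqx_i^2$ and $tqy_i^2$, so $t\ge\mathrm N\mathfrak d^{\delta}P_4^{-C}$. By Lemma 3.1, the terms with some $\mathrm N\mathfrak d_i>P_5$ contribute $\ll P_4^CP_5^{-\delta}$.

Finally we undo Step 1 and use the last assertion of Lemma 4.1. This replaces every $\overline R_i$ by $R_i^\sharp$.

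*Step 4: counting the pairs $(f,v)$.* We must now evaluate
$$\frac1B\int\sum_{\mathbf x\in W(F)\text{ good}}\Psi^\sharp(g^{-1}\mathbf t^{-1}\mathbf x)\,dg,$$
where $\Psi^\sharp$ is a sum of $P_5^{O(1)}$ functions of complexity $P_5^{O(1)}$, supported in a fixed compact set. We claim that this equals $\int_{W(\mathbb A)}\Psi^\sharp+O(P_6^{-\delta})$.

The boxes of weight less than $1/P_6$ contribute $O(P_5^C/P_6)$. If all $U_i\ge Z$, the remaining boxes are ordinary, with sides at least $Z^{1/2}$. For each $g$ the sum is then a Riemann sum, and the claim follows.

Otherwise there is a single index with $U_\iota\le1/Z$, and all boxes are cuspidal. In the quadric case $\iota=o$. Fix $v_\iota\neq0$ and replace the sum over the remaining variables by an integral. These variables range over an affine space with long sides; in the quadric case $a$ is determined by $v_\iota$. We obtain
$$U_\iota^{-2n}\int\sum_{0\ne v_\iota\in F^2}\Theta(g^{-1}v_\iota/U_\iota)\,dg,$$
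where $\Theta\ll P_5^C$ is the integral of $\Psi^\sharp$ along the fibres of $W$ over $v_\iota$. A given $h$ contributes $\ll P_5^C(U_\iota h)^{-n}$ to this expression, so the omitted values of $h$ can be restored. By Siegel's mean value theorem the result is $\int\Theta=\int\Psi^\sharp$.

*Step 5: the singular series.* We have
$$\int\Psi^\sharp=\int_{W(F_S)}\Psi_S\prod_i(\vartheta_i\sigma_i)(f(v_i))\ \cdot\sum_{\mathfrak d}\mathfrak s(\mathfrak d),\qquad\mathfrak s(\mathfrak d)=\int_{\prod_{w\notin S}W(\mathcal O_w)}\prod_i\frac{\chi_i(\mathfrak d_i)c_{\mathfrak d_i}(f(v_i))}{\mathrm N\mathfrak d_i},$$
where the sum is truncated as in $R_i^\sharp$.

Let $\mathfrak d\ne1$ be supported above a single place $w$, with residue field of size $q_w$, and let $e$ be its largest exponent. As in Step 3, the integral over $f$ vanishes unless $w^e\mid m$. In the quadric case we see this by translating $f$ by forms vanishing at $v_o$. So $\mathfrak s(\mathfrak d)\ll q_w^{-\delta e}$.

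Also, if $\mathfrak p\mid\mathfrak d_i$, the integrand is at most $q_w^{-1}+\mathbf 1_{\mathfrak p\mid f(v_i)}$ in absolute value. The loci $m=f(v_j)=0$ have codimension two in $W$, so $\mathfrak s(\mathfrak d)\ll q_w^{-2}$. By multiplicativity, $\sum|\mathfrak s(\mathfrak d)|\,\mathrm N\mathfrak d^\delta$ converges.

We may therefore complete the sum with error $O(P_4^{-\delta})$. By (4.1), the complete sum is $\prod_{w\notin S}\operatorname{vol}Y(\mathcal O_w)$. The densities $\sigma_w$ have only logarithmic singularities, so removing the $\vartheta_i$ costs $O(P_2^{-\delta})$. What remains is $\int\Phi$. ∎

## 8. Proofs of the theorems

### 8.1. Proof of Theorem 2.2(b)

Throughout, $\mathbf t$ is generic. Enlarge $S$ so that $\mathcal K$ has a compact set of representatives which are integral outside $S$. Given $\Phi$, we can choose a test function $\Phi'\ge0$ whose translates by these representatives all dominate $|\Phi|$. For any condition $\mathcal E$ on $(f,v)$ we then have
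$$\mathcal N_{|\Phi|\mathbf 1_{\mathcal E}}\le\overline{\mathcal N}_{\Phi'\mathbf 1_{\mathcal E}}.\tag{8.1}$$
In particular $\mathcal N_{|\Phi|}\ll1$, by Proposition 7.1.

It follows that, for a test function $\Phi$, the functions $k\mapsto\mathcal N_{k\Phi}(\mathbf t)$ on $\mathcal K$ are bounded and equicontinuous. Their non-trivial Fourier coefficients tend to zero by Proposition 6.2, and their means tend to $\int\Phi$. So they converge uniformly to $\int\Phi$. By Stone–Weierstrass,
$$\mathcal N_\Phi(\mathbf t)\to\int\Phi\qquad\text{whenever}\quad\Phi=\Phi_S\prod_{w\notin S}\mathbf 1_{Y(\mathcal O_w)},\quad\Phi_S\in C_c(Y(F_S)).\tag{8.2}$$

It remains to pass from $Y$ to $Y^{\rm s}$. For a prime $p$ outside $S$, let $\mathcal E_p$ be the event that one of the following holds at a prime above $p$:

* two of the $f(v_j)$, or all the $m_{jk}$, reduce to zero;
* $\mathfrak p^2\mid f(v_i)$ for a quadratic index $i$.

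By Proposition 2.1(a), an integral point avoiding $\mathcal E_p$ lies in $Y^{\rm s}(\mathcal O_w)$ for all $w\mid p$. Since (8.2) holds for arbitrarily large $S$, it suffices to show that $\bigcup_{p>p_0}\mathcal E_p$ contributes $O(p_0^{-1/2})+o(1)$.

The event $\mathcal E_p$ has density $O(p^{-2})$ in $W$, and the densities (4.1) have bounded moments. So it has measure $O(p^{-3/2})$ in $Y$. By (8.1) and Proposition 7.1, with $p$ adjoined to $S$, the primes $p_0<p\le P_0$ contribute $O(p_0^{-1/2}+P_0P_1^{-\delta})$.

The weights are tame, so for $p>P_0$ it suffices to bound the probability of the union by $O(P_0^{-\delta})$ in each box of weight at least $P_0^{-1/2}$. In such a box $x_\iota$ is a unit above $p$. So the first condition may be tested with $v_\iota=(1,0)$, and in the quadric case $a$ takes boundedly many values. In every box, the first condition thus says that the long coordinates reduce into one of finitely many fixed closed sets of codimension two.

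We bound this as in Ekedahl's sieve [Ek]. Project such a set along one coordinate. The image lies in a hypersurface $\mathcal R=0$, and the fibres are finite outside a closed set of codimension two, which is handled by induction. The value of $\mathcal R$ vanishes with probability $O(1/P_0)$. Otherwise it has $O(\mathscr L)$ prime factors, and each one above a prime $p>P_0$ allows a proportion $O(1/P_0)$ of the values of the last coordinate. The total probability is $O(\mathscr L/P_0)$.

For the second condition, $\mathfrak p^2$ lies in $\mathcal Q_i$, so Proposition 5.2 reduces us to a sum of densities. By Lemma 3.2(b), we may assume that neither $f$ nor $v_i$ is divisible by a prime above any $p>P_0$. The density is $O(\mathrm N\mathfrak p^{-2})$ unless $\mathfrak p$ divides $D$ (for $i\in J$) or $m$ (for $i\in I$). There are $O(\mathscr L)$ such primes, and for each the density is $O(1/p)$. The sum is $O(\mathscr L/P_0)$. ∎

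### 8.2. Proof of Theorem 1.1

We lift the height and the Tamagawa measure to the torsor, as in [Sal]. The gauge forms of $Y^{\rm s}$ and $G$ trivialise $\pi^*\omega_V^\vee$. Let $H(\mathbf y)^{-1}$ be the product of the local norms of the trivialising section at $\mathbf y\in Y^{\rm s}(\mathbb A)$. Then $H(\mathbf y)=H(\pi\mathbf y)$ for rational $\mathbf y$, and
$$H(g\mathbf y)=|\kappa(g)|\,H(\mathbf y),\qquad H(\mathbf y)^{-1}d\mathbf y=dg\,d\omega.\tag{8.3}$$
The convergence factors of $dg$ and $\omega$ cancel by Proposition 2.1(c).

We may assume that $\varphi$ depends on finitely many places. By Proposition 2.1(d), $\pi$ is surjective on rational and on adelic points. A partition of unity gives $\Phi$ as in Theorem 2.2(b) with $\int_{G(\mathbb A)}\Phi(g^{-1}\mathbf y)\,dg=\varphi(\pi\mathbf y)$. For $\eta\in C_c(\mathbb R_{>0})$, unfolding and Proposition 2.1(b) give
$$\sum_{\xi\in\mathcal U(\widetilde X)}\varphi(\xi)\,\eta\Big(\frac{H(\xi)}B\Big)=\int_{G(F)\backslash G(\mathbb A)}\sum_{\mathbf y\text{ good}}\Phi(g^{-1}\mathbf y)\,\eta\Big(\frac{|\kappa(g)|\,H(g^{-1}\mathbf y)}B\Big)dg.$$

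Write $g=\mathbf t\,g_1k$, with $g_1\in\mathrm{SL}_2(F)\backslash\mathrm{SL}_2(\mathbb A)$. Here $k$ runs over relatively compact representatives for the norm one adelic quotient of the torus $G/\mathrm{SL}_2$. Since $G$ has Tamagawa number one, $dk$ is a probability measure. Put $\Phi_s=\Phi\cdot\eta(e^sH)$. The last integral equals
$$B\int_{\mathbb R}e^s\int_{|\kappa(\mathbf t)|=Be^s}\int\mathcal N_{k\Phi_s}(\mathbf t)\,dk\,d\mathbf t\,ds,$$
and only a bounded range of $s$ contributes.

The slice of the dual effective cone has volume $\sim\alpha(V)\mathscr L^{\rho-1}$. The non-generic $\mathbf t$ lie within $O(\sqrt{\mathscr L})$ of finitely many hyperplanes through the origin, so they occupy volume $O(\mathscr L^{\rho-3/2})$. By Theorem 2.2(a), they contribute $O(B\mathscr L^{\rho-3/2+\epsilon})$. For generic $\mathbf t$ we use Theorem 2.2(b) and dominated convergence, justified by (8.1). By (8.3), the result is
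$$\Big(\alpha(V)\int_0^\infty\eta(x)\,dx\int\varphi\,d\omega+o(1)\Big)B\mathscr L^{\rho-1}.$$
Approximation and dyadic summation allow us to take $\eta=\mathbf 1_{(0,1]}$. As $\rho-1=\operatorname{rk}\operatorname{Pic}X$, this proves the theorem with $\mathcal U(\widetilde X)$ in place of $V(F)\setminus\mathcal Z_X$. In degree $6$ these sets are equal.

In higher degree, we claim that finitely many sets $\mathcal U(\widetilde X_1),\dots,\mathcal U(\widetilde X_N)$ cover $V(F)\setminus\mathcal Z_X$. A reduced geometric subscheme which satisfies neither condition 2 nor condition 3 on $X$ satisfies neither on a general blow-up. The centres defined over $F$ are Zariski dense. This remains true in the quadric case if we prescribe their algebra $L$, provided that $X(L)\ne\emptyset$. By noetherianity, finitely many blow-ups deal with these two conditions.

Outside the quadric case $\Omega_{\widetilde X}=\Omega_X$, and the claim follows. In the quadric case $\Omega_{\widetilde X}=\Omega_XL$, and we use two finite families, with algebras $L_1$ and $L_2$. We take $L_2$ to be the field of a point of $\mathcal U(\widetilde X_1)$, where $\widetilde X_1$ is in the first family. Then $\Omega_XL_1\cap\Omega_XL_2=\Omega_X$, which proves the claim.

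The closure in $V(\mathbb A)$ of a thin set has Tamagawa measure zero, by [Se, Thm. 3.6.2]; compare [BL, Thm. 1.2]. We have proved equidistribution on each $\mathcal U(\widetilde X_l)$, so its thin subset $\mathcal U(\widetilde X_l)\setminus\mathcal U(\widetilde X_1)$ contributes $o(B\mathscr L^{\rho-1})$. Hence $V(F)\setminus\mathcal Z_X$ satisfies the same asymptotic formula as $\mathcal U(\widetilde X_1)$. The assertions about $\beta(V)$ and $\operatorname{Br}V$ are in Proposition 2.1(d). ∎
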